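\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathsf E}
\newcommand{\A}{\mathsf A}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bt}{\mathbf t}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cR}{\mathcal R}
\newcommand{\fs}[1]{[\![#1]\!]}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}

\title{A converse to the Drinfeld--Jimbo construction of $R$-matrices}
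\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the mid-1980s, Drinfeld and Jimbo showed that representations of Yangians and quantum affine algebras produce solutions of the quantum Yang--Baxter equation. We prove a converse. Every irreducible finite-dimensional solution of the additive equation with $R(\infty)=1$ is, up to a scalar, a tensor product of Yangian $R$-matrices. Every irreducible solution of the multiplicative equation for which $R(0)$ is diagonal, with entries generating a torsion-free group, arises in the same way from quantum groups of finite or affine type, up to an abelian twist. No Lie algebra, unitarity condition or deformation parameter is assumed. Reducible solutions are block triangular, with diagonal blocks of the same kind.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

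\subsection{}
Let $V$ be a finite-dimensional complex vector space. The quantum Yang--Baxter equation for a series $R$ with coefficients in $\End(V\otimes V)$ has an additive and a multiplicative form:
\begin{align}
R_{12}(u)R_{13}(u+v)R_{23}(v)&=R_{23}(v)R_{13}(u+v)R_{12}(u),\label{add}\\
R_{12}(z)R_{13}(zw)R_{23}(w)&=R_{23}(w)R_{13}(zw)R_{12}(z).\label{mult}
\end{align}
Drinfeld introduced the Yangian $Y(\g)$ and its universal $R$-matrix $\cR(u)$ in order to solve \eqref{add} \cite{Dr1}. Quantum affine algebras do the same for \eqref{mult} \cite{Dr2,J}. Wendlandt \cite{W}, proving a conjecture of Khoroshkin and Tolstoy \cite{KT}, showed that the two constructions have a common origin: $\cR(u)$, like its trigonometric counterpart, is the canonical tensor of a quantum double.

These results explain why quantum groups give solutions, but not whether there are other solutions. In this article we show that, under a condition on the value of $R$ at one point, quantum groups give all the irreducible ones.

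\subsection{Main results}
We call a solution \emph{admissible} if it has one of the following two forms.
\begin{itemize}
\item It is a solution $R(u)\in 1+u^{-1}\End(V^{\otimes2})\fs{u^{-1}}$ of \eqref{add}.
\item It is a solution $R(z)\in\End(V^{\otimes2})\fs{z}$ of \eqref{mult}, and $V$ has a basis with $R(0)(v_a\otimes v_b)=q_{ab}\,v_a\otimes v_b$, where the $q_{ab}$ generate a torsion-free subgroup of $\C^\times$.
\end{itemize}
A subspace $W\subset V$ is \emph{invariant} if $R$ preserves $W\otimes V$ and $V\otimes W$. We call $R$ \emph{irreducible} if $0$ and $V$ are the only invariant subspaces. This is automatic if $R$ is \emph{regular}, that is, if some scalar multiple of $R$ is a rational function taking the flip of $V\otimes V$ as a value.

Each finite-dimensional $Y(\g)$-module $W$ carries a solution $\cR_W(u)$ of \eqref{add}. Now let $U_q(\mathfrak a)$ be a Drinfeld--Jimbo algebra of finite or (possibly twisted) affine type, with $q$ not a root of unity, and give its simple roots positive integral degrees. Each finite-dimensional type $1$ module $W$ then carries a solution $\cR_W(z)$ of \eqref{mult}. Both constructions are recalled below.

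\begin{theoremintro}\label{T:irr}
Let $R$ be an irreducible admissible solution on $V$.
\begin{enumerate}
\item In the additive case, there are simple Lie algebras $\g_k$, numbers $\hbar_k\in\C^\times$, nontrivial irreducible $Y(\g_k)$-modules $V_k$ and a scalar series $g$ such that
\[
V\cong V_1\otimes\dots\otimes V_n\quad\text{and}\quad R(u)=g(u)\bigotimes_{k=1}^n\cR_{V_k}(u/\hbar_k).
\]
The triples $(\g_k,\hbar_k,V_k)$ are unique up to order, isomorphism, and shifts of the $V_k$.
\item In the multiplicative case, there are nontrivial irreducible modules $V_k$ over algebras $U_{q_k}(\mathfrak a_k)$ as above such that, after an abelian twist,
\[
V\cong V_1\otimes\dots\otimes V_n\quad\text{and}\quad R(z)=g(z)\bigotimes_{k=1}^n\cR_{V_k}(z).
\]
\end{enumerate}
Conversely, all these tensor products are irreducible solutions.
\end{theoremintro}

In particular, the irreducible rational solutions with $R(\infty)=1$ are classified by Dynkin diagrams, scales $\hbar_k$ and Drinfeld polynomials \cite{Dr3}. Nonabelian symmetry, unitarity and rationality turn out to be consequences of \eqref{add}; see Corollary \ref{C:auto}. We deduce Theorem \ref{T:irr} from the following statement about arbitrary solutions.

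\begin{theoremintro}\label{T:flag}
Let $R$ be an admissible solution. In the multiplicative case assume that $q_{ab}=q_{ba}$, as can be arranged by an abelian twist. Then $V$ has a flag of invariant subspaces with the following properties.
\begin{enumerate}
\item $\gr V$ is a direct sum of irreducible modules $W_a$ over an algebra $\bigotimes_kY(\g_k)$, respectively $\bigotimes_kU_{q_k}(\mathfrak a_k)$.
\item The induced solution acts on each $W_a\otimes W_b$ as a scalar series times the product of the universal $R$-matrices of the factors, evaluated at $u/\hbar_k$, respectively $z$.
\end{enumerate}
\end{theoremintro}

The proof has two halves. In the first, we extract an action of a quantum group from the coefficients of $R$ and divide $R$ by its universal $R$-matrix. The quotient $R'$ is again a solution, and it has no further quantum group factor. A priori it could still be irreducible. For instance, it might start at order $u^{-7}$ with a nilpotent coefficient, and then no classical limit gives any information about it.

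The second half excludes this by geometric invariant theory. We show that, up to block scalars, $R'-1$ is an unstable vector for $\GL(V)$. The Yang--Baxter equation then forces Kempf's optimal destabilizing flag to consist of invariant subspaces.

\subsection{Motivation}
Belavin and Drinfeld \cite{BD} classified the nondegenerate solutions of the classical Yang--Baxter equation into rational, trigonometric and elliptic types. For the quantum equation, the closest earlier statement known to us is the converse announced by Drinfeld in \cite{Dr1}. There the coefficient of $u^{-1}$ is assumed to be the Casimir tensor of a simple Lie algebra acting irreducibly on $V$. This supplies the Lie algebra in advance, and it excludes most Yangian modules, among them the smallest nontrivial one in type $E_8$. Classifications without a symmetry assumption have been obtained in small dimensions; see for instance \cite{LPR}.

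Several ideas in the first half of our proof are borrowed. Section \ref{S:yangian} follows Drinfeld in recovering the Yangian from two coefficients of $R$; compare \cite[Ch.~5]{MO} and \cite{CWY}. Section \ref{S:affine} is related to Fr{\o}nsdal's recursive solution of the constant equation \cite{Fr}, and to the characterizations of quantum groups in \cite{Ro,SV,AS}. To our knowledge, Section \ref{S:solvable} and the two theorems above are new.

\subsection{Remarks}
We do not classify the solutions that fail to be admissible, and the conclusions are false for them in general. If $P$ denotes the flip, then $\operatorname{diag}(1,1,1,-1)+P/u$ is an irreducible rational solution coming from a Lie superalgebra. Its trigonometric analogue has $R(0)=\operatorname{diag}(q,1,1,-q^{-1})$, so torsion must be excluded. Elliptic solutions, roots of unity and nonabelian twists also lie outside our scope. Finite dimension is essential, as the affine Yangian shows \cite{AGW}.

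The passage to $\gr V$ in Theorem \ref{T:flag} cannot be avoided either: any series with coefficients in $A\otimes A$, for a commutative subalgebra $A\subset\End V$, is a solution.

\subsection{Outline}
Section \ref{S:prelim} collects elementary facts about solutions and the invariant theory we need. Sections \ref{S:yangian} and \ref{S:affine} split off the quantum group factor in the additive and multiplicative cases. Section \ref{S:solvable} treats the remaining factor in both cases at once. The main theorems are proved in Section \ref{S:final}.

\section{Formal solutions}\label{S:prelim}

\subsection{Conventions}
Set $\E=\End V$. Put $s=u^{-1}$ in the additive case and $s=z$ in the multiplicative case, and write $R=\sum_{j\ge0}R^{(j)}s^j$. We call $R$ \emph{normalized} if $R^{(0)}=1$.

Equation \eqref{add} is read in the ring of formal sums of homogeneous rational functions of $u,v$ of degree at most $0$. Let $(s_{12},s_{13},s_{23})$ denote $(u^{-1},(u+v)^{-1},v^{-1})$, respectively $(z,zw,w)$. Both equations take place in an integral domain in which any two of the $s_{ij}$ are independent variables.

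The \emph{first legs} of a tensor $X\in\E\otimes\E$ are the matrices $(1\otimes\phi)X$ with $\phi\in\E^*$, and its \emph{second legs} are the matrices $(\phi\otimes1)X$. The legs of a series are those of its coefficients. Let $\A(R)$ be the unital algebra generated by all the legs of $R$. The invariant subspaces are exactly the $\A(R)$-submodules of $V$. We use two immediate facts throughout.
\begin{itemize}
\item If $R$ is a solution, so is $R_{21}$. This exchanges first and second legs.
\item Suppose $R=R'R''$, where the factors are invertible and the legs of $R'$ commute with those of $R''$. If two of these series are solutions, so is the third.
\end{itemize}

For $x\in\E$, put $\square x=x\otimes1+1\otimes x$. The \emph{symmetry algebra} of $R$ is
\[
\s(R)=\{x\in\E:[\square x,R]=0\}.
\]
It is the Lie algebra of the stabilizer of $R$ in $\GL(V)$. We also set $\square_jx=\square x$ in the additive case, and $\square_jx=x\otimes1+z^j(1\otimes x)$ in the multiplicative case.

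\begin{lemma}\label{L:first}
Let $R$ be a normalized solution and let $j\ge1$. Let $\mathsf P\subset\E$ be a unital subalgebra containing the second legs of $R^{(i)}$ for all $i<j$. For each second leg $x$ of $R^{(j)}$ there are polynomials $D,D'$ in $u$, respectively $z$, with coefficients in $\mathsf P\otimes\mathsf P$, such that
\begin{equation}\label{first}
R\cdot(\square_jx+D)=(\square_jx+D')\cdot R.
\end{equation}
They vanish if $R^{(i)}=0$ for $0<i<j$. In the multiplicative case, $D'(z)=z^jD_{21}(z^{-1})$.
\end{lemma}
\begin{proof}
Number the tensor factors $0,1,2$ and write $x=(\phi\otimes1)R^{(j)}$. In the additive case, expand
\begin{equation}\label{RTT}
R_{12}(u)R_{02}(v+u)R_{01}(v)=R_{01}(v)R_{02}(v+u)R_{12}(u)
\end{equation}
in powers of $v^{-1}$, take the coefficient of $v^{-j}$, and apply $\phi$ in factor $0$. In the multiplicative case, do the same with the coefficient of $w^j$ in
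\[
R_{12}(z)R_{02}(wz)R_{01}(w)=R_{01}(w)R_{02}(wz)R_{12}(z).
\]
This gives $D=\sum_{0<i<j}z^i\phi_0(R^{(i)}_{02}R^{(j-i)}_{01})$ and $D'=\sum_{0<i<j}z^i\phi_0(R^{(j-i)}_{01}R^{(i)}_{02})$.
\end{proof}

\subsection{Gradings}
By a \emph{grading} we mean a diagonalizable $\gamma\in\E$ with rational eigenvalues. The \emph{$\gamma$-weights} of a tensor in $\E^{\otimes n}$, or of a series of such tensors, are taken with respect to the adjoint action of $\gamma$ on all factors.

\begin{lemma}\label{L:triple}
Let $x\neq0$ be a nilpotent matrix which is a weight vector for a torus $T\subset\GL(V)$. There is an $\fsl_2$-triple $(x,h,y)$ in $\E$ such that $h$ commutes with $T$. If $X\in\E^{\otimes2}\fs{s^{\pm1}}$ commutes with $\square_jx$, then all the $h$-weights of $X$ are nonnegative.
\end{lemma}
\begin{proof}
A Jordan basis for $x$ consisting of $T$-weight vectors provides the triple. The commutators with $\square_jx$, $\square h$ and $\square_{-j}y$ define an action of $\fsl_2$ on $\E^{\otimes2}\fs{s^{\pm1}}$. In this action $h$ is diagonalizable with finitely many eigenvalues, so the action is locally finite. Its highest weight vectors therefore have nonnegative weight.
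\end{proof}

Parts (1) and (3) of the next theorem are Theorem 1.4, and Theorem 3.4 with Corollary 3.5, of \cite{Ke}. Part (2) is Matsushima's criterion \cite{Ma}.

\begin{theorem}\label{T:GIT}
Let $X$ be a nonzero vector in a finite-dimensional rational representation of $\GL(V)$. For a grading $\gamma$, let $\mu(\gamma)$ be the lowest $\gamma$-weight of $X$.
\begin{enumerate}
\item There is a $\gamma$ with $\mu(\gamma)\ge0$ such that the weight zero component of $X$ has a closed orbit.
\item If the orbit of $X$ is closed, then the stabilizer of $X$ is reductive.
\item If $\mu$ takes a positive value, then $\mu(\gamma)/\sqrt{\tr\gamma^2}$ attains a maximum. For a maximizing $\gamma$, the flag of subspaces $V_{\gamma\ge k}$, $k\in\mathbb Q$, is preserved by the stabilizer of $X$.
\end{enumerate}
\end{theorem}

The theorem applies to series, because $X\in\E^{\otimes2}\fs{s}$ lies in $\E^{\otimes2}\otimes F$, where $F$ is the finite-dimensional span of its matrix entries.

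\section{The Yangian factor}\label{S:yangian}

In this section we find a Yangian inside an additive solution and divide by its $R$-matrix. The outcome is Theorem \ref{T:Yfactor}.

\subsection{The Yangian}
Fix a nonzero invariant form on each simple Lie algebra $\g$, with Casimir tensor $\Omega$. We take $\hbar=1$ in the definition of $Y=Y(\g)$.

Let $\widetilde Y$ be the algebra generated by $U(\g)$ and elements $J(x)$, linear in $x\in\g$, subject only to $[y,J(x)]=J([y,x])$. It has a coproduct and a shift homomorphism given by
\begin{gather*}
\Delta(x)=\square x,\qquad \Delta(J(x))=\square J(x)+\tfrac12[x\otimes1,\Omega],\\
\tau_u(x)=x,\qquad\tau_u(J(x))=J(x)+ux.
\end{gather*}
The Yangian is a quotient of $\widetilde Y$ to which $\Delta$ and $\tau_u$ descend, and $\gr Y=U(\g[t])$ for the filtration by degree in $J$ \cite{Dr1,GRW}. A \emph{shift} of a module is its pullback by $\tau_c$ for some $c\in\C$.

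Put $\Delta_u=(\tau_u\otimes1)\Delta$ and $\Delta_u^{\mathrm{op}}=(\tau_u\otimes1)\Delta^{\mathrm{op}}$. The universal $R$-matrix
\[
\cR(u)=1+\Omega/u+\cdots\in Y^{\otimes2}\fs{u^{-1}}
\]
satisfies \eqref{add}, the unitarity relation $\cR(u)\cR_{21}(-u)=1$, and
\begin{equation}\label{inter}
\cR(u)\Delta_u(a)=\Delta^{\mathrm{op}}_u(a)\cR(u)\quad\text{for all }a\in Y.
\end{equation}
See \cite[Thm.~3]{Dr1}, \cite[Thm.~7.4]{GTW} and \cite[\S3.6]{W}. We write $\cR_W(u)$ for its action on $W\otimes W$.

\begin{lemma}\label{L:rel}
The kernel of $\widetilde Y\to Y$ is generated by a $\g$-submodule $\mathsf K$ with no trivial or adjoint constituent, whose elements are primitive and fixed by $\tau_u$.
\end{lemma}
\begin{proof}
The Lie algebra $t\g[t]$ is generated by $t\g$, with space of relations $H_2(t\g[t])$. By \cite{GL}, this space lies in a single degree $d$. If $\g\neq\fsl_2$, then $d=2$ and its highest weights have the form $2\theta-\alpha_i$, where $\theta$ is the highest root. If $\g=\fsl_2$, then $d=3$ and it is irreducible of dimension $5$.

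As $\gr Y=U(\g[t])$, the map $\widetilde Y\to Y$ is injective in filtered degree less than $d$, and its kernel is generated by a $\g$-equivariant lift $\mathsf K$ of $H_2$. The leading term of $k\in\mathsf K$ is a Lie polynomial in the $J(x)$. Hence $\Delta(k)-\square k$ and $\tau_u(k)-k$ have filtered degree less than $d$. They map to zero in $Y^{\otimes2}$ and $Y[u]$, so they vanish.
\end{proof}

\begin{lemma}\label{L:dense}
Let $V$ be a $Y$-module and let $\mathsf B\subset\E$ be the image of $Y$. The operators $\Delta_u(a)$, $a\in Y$, span $(\mathsf B\otimes\mathsf B)(\!(u^{-1})\!)$ over $\C(\!(u^{-1})\!)$.
\end{lemma}
\begin{proof}
Consider the elements of the span which are regular at $u=\infty$. Their values at $\infty$ form a subalgebra $\mathsf D\subset\mathsf B\otimes\mathsf B$. By Nakayama's lemma, it suffices to show that $\mathsf D=\mathsf B\otimes\mathsf B$.

Put $X(x)=u^{-1}\Delta_u(J(x))=x\otimes1+u^{-1}\Delta(J(x))$. These elements, together with the $\square x$, show that $\mathsf D$ contains the image of $U(\g)^{\otimes2}$. Modulo that image, the value of $u\big([X(x),X(y)]-X([x,y])\big)$ at $\infty$ is
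\[
J([x,y])\otimes1-1\otimes J([x,y]).
\]
Bracketing with $\g\otimes1$ gives $J(\g)\otimes1\subset\mathsf D$. It follows that $1\otimes J(\g)\subset\mathsf D$ as well.
\end{proof}

\subsection{The first coefficient}
Let $R$ be an admissible additive solution, and put $r=R^{(1)}$. By Lemma \ref{L:first} with $j=1$, applied to $R$ and to $R_{21}$, the tensor $r$ is an invariant element of $\s(R)\otimes\s(R)$.

\begin{lemma}\label{L:classical}
Let $\s\subset\E$ be a Lie subalgebra and let $r\in\s\otimes\s$ be $\s$-invariant. The following are equivalent.
\begin{enumerate}
\item The operator $[r_{12},r_{13}]$ on $V^{\otimes3}$ is not nilpotent.
\item There is a decomposition $\s=\g\oplus\s'$ into ideals, with $\g$ simple, such that $r\in\hbar\Omega+\s'\otimes\s'$ for some $\hbar\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar V$ be the semisimplification of the $\s$-module $V$. The image $\bar\s$ of $\s$ in $\End\bar V$ is reductive; let $\bar\g_k$ be its simple ideals. The image of $r$ has the form $\sum_k\hbar_k\Omega^k$ plus a tensor with central legs. So $[r_{12},r_{13}]$ acts on $\bar V^{\otimes3}$ as
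\[
\sum\nolimits_k\hbar_k^2\,[\Omega^k_{12},\Omega^k_{13}].
\]
The commutators in this sum are linearly independent and commute with each other. They are skew-hermitian for an inner product invariant under compact forms of the $\bar\g_k$, hence semisimple. Thus (1) holds if and only if some $\hbar_k$ is nonzero. This is the case if (2) holds.

Conversely, let $\hbar_k\neq0$, and view $r$ as an $\s$-module map $\s^*\to\s$. The image $\g$ of the submodule $\bar\g_k^*\subset\s^*$ is an ideal which projects isomorphically onto $\bar\g_k$. Take $\s'$ to be its centralizer. The invariance of $r$ under $\g$ then gives (2).
\end{proof}

\begin{definition}\label{D:solv}
A normalized solution is \emph{solvable} if it is multiplicative, or if it is additive and $[R^{(1)}_{12},R^{(1)}_{13}]$ is nilpotent.
\end{definition}

\subsection{The factorization}

\begin{proposition}\label{P:Y}
Let $R$ be an admissible additive solution. Suppose that $\s=\s(R)$ and $r=R^{(1)}$ satisfy Lemma \ref{L:classical}\,(2) with $\hbar=1$.
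\begin{enumerate}
\item The action of $\g$ on $V$ extends to an action of $Y(\g)$ such that $R(u)$ satisfies \eqref{inter}. The extension is unique up to a shift, and its image lies in $\A(R)$.
\item The legs of $R'(u)=\cR_V(u)^{-1}R(u)$ commute with $Y(\g)$. In particular, $R'$ is a solution.
\end{enumerate}
\end{proposition}
\begin{proof}[Proof of (1)]
Write $\tr(xy)=\kappa\,(x,y)$ for $x,y\in\g$, with $\kappa\neq0$, and set $\phi_x=\kappa^{-1}\tr(x\,\cdot)\in\E^*$. Since $\g$ is perfect and commutes with $\s'$, the functional $\phi_x$ vanishes on $\s'$. Hence $(\phi_x\otimes1)r=x$. Define
\begin{equation}\label{J}
J(x)=(\phi_x\otimes1)\,\ell,\qquad\text{where }\ \ell=R^{(2)}-\tfrac12r^2.
\end{equation}
The tensor $\ell$ is $\s$-invariant, so $[y,J(x)]=J([y,x])$ for all $y\in\s$. We obtain an algebra homomorphism $\pi:\widetilde Y\to\A(R)$.

Take the coefficient of $v^{-2}$ in \eqref{RTT}. Since $r_{01}+r_{02}$ commutes with $R_{12}(u)$, we may add $u(r_{01}+r_{02})-\frac12(r_{01}+r_{02})^2$ to the factor multiplying $R_{12}(u)$ on each side. This gives
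\[
R_{12}(u)\big(\ell_{01}+\ell_{02}+ur_{01}+\tfrac12[r_{02},r_{01}]\big)=\big(\ell_{01}+\ell_{02}+ur_{01}-\tfrac12[r_{02},r_{01}]\big)R_{12}(u).
\]
The invariance of $r$ implies $[r_{02},r_{01}]=[r_{01},r_{12}]$, and $\phi_x$ applied in factor $0$ sends this to $[x\otimes1,r]=[x\otimes1,\Omega]$. Thus $R$ satisfies \eqref{inter} for $a=J(x)$, and so for all $a\in\widetilde Y$.

Taking $a\in\mathsf K$ and using Lemma \ref{L:rel}, we find that $\pi(\mathsf K)\subset\s=\g\oplus\s'$. This space has only adjoint and trivial constituents under $\g$. Hence $\pi(\mathsf K)=0$, and $\pi$ descends to $Y(\g)$.

If $J'$ defines a second extension, then \eqref{inter} shows that $J'-J$ is a $\g$-equivariant map $\g\to\s$. So $J'(x)=J(x)+cx$ for some $c\in\C$.
\end{proof}
\begin{proof}[Proof of (2)]
Both $R$ and $\cR_V$ satisfy \eqref{inter}, so $R'$ commutes with $\Delta_u(Y)$. By Lemma \ref{L:dense}, it commutes with $\mathsf B\otimes\mathsf B$.
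\end{proof}

\begin{theorem}\label{T:Yfactor}
Let $R$ be an admissible additive solution. There are commuting actions of Yangians $Y(\g_1),\dots,Y(\g_n)$ on $V$ and numbers $\hbar_k\in\C^\times$ such that
\[
R(u)=\prod_{k=1}^n\cR^{\g_k}_V(u/\hbar_k)\cdot R'(u),
\]
where $R'$ is a solvable solution whose legs commute with every $Y(\g_k)$.
\end{theorem}
\begin{proof}
If $R$ is solvable, take $n=0$. Otherwise, apply Lemma \ref{L:classical}, and then apply Proposition \ref{P:Y} to $R(\hbar u)$. We get $R(u)=\cR_V(u/\hbar)R'(u)$, where the first coefficient $r-\hbar\Omega$ of $R'$ is a tensor of smaller rank than $r$. Repeat the procedure with $R'$. All later actions, and the legs of all later quotients, lie in $\A(R')$ and therefore commute with $Y(\g)$.
\end{proof}

\section{The quantum affine factor}\label{S:affine}

We now prove the multiplicative counterpart of Theorem \ref{T:Yfactor}. Throughout this section, $R$ is an admissible multiplicative solution.

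\subsection{Drinfeld--Jimbo algebras}\label{SS:DJ}
Let $(a_{ij})$ be an indecomposable Cartan matrix of finite or affine type, with symmetrizers $d_i$. Let $q=e^\eta$ be a complex number which is not a root of unity, and put $q_i=q^{d_i}$. The algebra $U_q(\mathfrak a)$ has generators $e_i,f_i,K_i^{\pm1}$, which we normalize so that
\[
[e_i,f_j]=\delta_{ij}(K_i-K_i^{-1}).
\]
The weights of a finite-dimensional type $1$ module $W$ lie in the weight lattice of the underlying finite root system. Let $\bt$ act on $W_\lambda\otimes W_\nu$ by $\eta(\lambda,\nu)$, where $(\alpha_i,\alpha_j)=d_ia_{ij}$.

Give each $e_i$ a positive integral degree $m_i$. Let $\Theta(z)$ be the quasi-$R$-matrix, with each term multiplied by $z$ to the degree of its first factor. Its first legs are polynomials in the $e_i$, its second legs are polynomials in the $f_i$, and
\begin{equation}\label{Theta}
\Theta(z)=1+\sum\nolimits_iz^{m_i}e_i\otimes f_i+(\text{terms of degree at least two in the }e_i).
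\end{equation}
The terms which involve only a subset of the indices form the quasi-$R$-matrix of the corresponding subdiagram. The series $\cR_W(z)=e^{\bt}\,\Theta(z)$ solves \eqref{mult}; see \cite[\S13]{Dr2}, \cite[Ch.~4]{Lu} and \cite{Da}.

\subsection{The constant term}\label{SS:const}
The group generated by the $q_{ab}$ is free abelian, so it admits a logarithm which is a group homomorphism. Let $\Lambda\subset\C$ be the $\mathbb Q$-span of its values. Then $\exp$ is injective on $\Lambda$. Write $R(0)=e^{\bt}$, where $\bt$ is diagonal with entries $\log q_{ab}$, and let $\ft$ be the span of the legs of $\bt$.

Setting $z=0$ in \eqref{mult} shows that $R_{23}$ commutes with $e^{\bt_{12}+\bt_{13}}$, hence with $\bt_{12}+\bt_{13}$. The same holds for the solution $R_{21}$. Thus $\ft\subset\s(R)$.

For a skew-symmetric $\sigma\in\ft\otimes\ft$, the \emph{abelian twist} $R^\sigma=e^\sigma Re^\sigma$ is again a solution \cite{Re}. For $\sigma=(\bt_{21}-\bt)/4$ it is admissible, with symmetric constant term.

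\begin{lemma}\label{L:twist}
If $R$ is irreducible, then so is $R^\sigma$.
\end{lemma}
\begin{proof}
The Zariski closure of $\exp\ft$ is a torus which fixes $R^\sigma$. It therefore acts on the projective variety of $R^\sigma$-invariant subspaces of a given dimension. If this variety is nonempty, it has a fixed point. A fixed point is an invariant subspace for $R$.
\end{proof}

From now on we assume that $\bt$ is symmetric. It then defines a nondegenerate symmetric form $(\,,\,)$ on $\ft^*$. The form takes values in $\Lambda$ on the group $L\subset\ft^*$ generated by the weights of $V$. For $\alpha\in L$, let $K_\alpha$ act on $V_\lambda$ by $e^{(\alpha,\lambda)}$. Note that $K_\alpha^2\neq1$ when $\alpha\neq0$. In the rest of this section, ``weight'' means $\ft$-weight.

Let $X=\sum_kx_k\otimes y_k$, where $x_k$ and $y_k$ have weights $\beta_k$ and $-\beta_k$. We write $X^\pm_{13}=\sum_kx_k\otimes K_{\beta_k}^{\pm1}\otimes y_k$. For a series $X$ of total weight zero, set
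\[
\mathrm{YB}(X)=X_{12}(z)X^+_{13}(zw)X_{23}(w)-X_{23}(w)X^-_{13}(zw)X_{12}(z).
\]
Moving the three exponentials in \eqref{mult} to the left shows that $e^{\bt}X$ is a solution if and only if $\mathrm{YB}(X)=0$.

\subsection{Chevalley systems}

\begin{definition}
A \emph{Chevalley system} is a family of weights $\alpha_i\in L\setminus\{0\}$, positive integers $m_i$, and matrices $e_i,f_i$ of weights $\alpha_i,-\alpha_i$, such that $[e_i,f_j]=\delta_{ij}(K_{\alpha_i}-K_{\alpha_i}^{-1})$.
\end{definition}

Bracketing with the $f_j$ shows that the $e_i$ are linearly independent. So a Chevalley system has at most $\dim\E$ members.

\begin{lemma}\label{L:chev}
Fix a Chevalley system.
\begin{enumerate}
\item A matrix of weight zero commutes with $e_i$ if and only if it commutes with $f_i$.
\item The system defines a type $1$ action on $V$ of an algebra $\bigotimes_kU_{q_k}(\mathfrak a_k)$, with factors as in Section \ref{SS:DJ}.
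\item The product $\Theta$ of the quasi-$R$-matrices of the factors satisfies $\mathrm{YB}(\Theta)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $K_i=K_{\alpha_i}$. If $(\alpha_i,\alpha_i)=0$, then $e_i$ and $f_i$ preserve the eigenspaces of $K_i$. Taking traces on them gives $K_i^2=1$, a contradiction. So $q_i=e^{(\alpha_i,\alpha_i)/2}$ is not a root of unity, and $e_i,f_i,K_i$ define an action of $U_{q_i}(\fsl_2)$. It is of type $1$, because $\exp\Lambda$ is torsion-free. Hence $2(\alpha_i,\lambda)/(\alpha_i,\alpha_i)\in\mathbb Z$ for $\lambda\in L$, and the reflection in $\alpha_i$ permutes the weights of $V$. Put $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$.

In the adjoint action of $U_{q_i}(\fsl_2)$ on $\E$, the generators $e_i$ and $f_i$ act by
\[
x\mapsto e_ix-K_ixK_i^{-1}e_i\qquad\text{and}\qquad x\mapsto[f_i,x]K_i.
\]
A highest or lowest weight vector of weight zero is invariant, which proves (1). For $j\neq i$, the matrix $e_j$ is a lowest weight vector. So $a_{ij}\le0$, and the quantum Serre relations hold for the $e_i$. The argument for the $f_i$ is symmetric.

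The reflections generate a finite group, since they permute the weights of $V$. Choose a positive definite form on $L\otimes_{\mathbb Z}\mathbb R$ invariant under this group. The integers $a_{ij}$ can equally be computed with this form, so $(a_{ij})$ is a generalized Cartan matrix with a positive semidefinite symmetrization. Its components are therefore of finite or affine type, and their null roots vanish in $L$. On the $k$-th component we have $(\alpha_i,\alpha_j)=\eta_kd_ia_{ij}$ for some nonzero $\eta_k\in\Lambda$. This proves (2), with $q_k=e^{\eta_k}$.

The spans of the components in $\ft^*$ are thus nondegenerate and mutually orthogonal. Hence
\begin{equation}\label{t0}
\bt=\bt_0+\sum\nolimits_k\bt_k,
\end{equation}
where $\bt_k$ is the tensor of Section \ref{SS:DJ} for the $k$-th component, and the legs of $\bt_0\in\ft\otimes\ft$ commute with all the $e_i$ and $f_i$. So $e^{\bt}\Theta$ is a product of solutions with mutually commuting legs. This proves (3).
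\end{proof}

\subsection{The factorization}

\begin{theorem}\label{T:Ufactor}
There is a Chevalley system such that $R(z)=e^{\bt}\,\Theta(z)R'(z)$, where $R'$ is a normalized solution whose legs commute with $\ft$ and with all the $e_i,f_i$.
\end{theorem}
\begin{proof}
We construct the system one degree at a time. Let $m\ge1$. Suppose we have a Chevalley system with all $m_i<m$, and a polynomial $R'$ of degree less than $m$ with constant term $1$, such that the legs of $R'$ commute with $\ft$ and the $e_i,f_i$, and
\[
e^{-\bt}R\equiv\Theta R'+z^m\rho\pmod{z^{m+1}}
\]
for some tensor $\rho$. For $m=1$, the empty system will do. Since $\rho$ has total weight zero, we can write $\rho=\sum_kx_k\otimes y_k$, where $\{x_k\}$ and $\{y_k\}$ are linearly independent families of weights $\beta_k$ and $-\beta_k$. We compute modulo $(z^{m+1},w^{m+1})$.

\smallskip\emph{Step 1: the equation for $\rho$.}
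By Lemma \ref{L:chev}\,(3), we have
\[
\mathrm{YB}(\Theta R')=\Theta_{12}(z)\Theta^+_{13}(zw)\Theta_{23}(w)\,\mathrm{YB}(R').
\]
The left side vanishes modulo $(z^m,w^m)$, because $\mathrm{YB}(e^{-\bt}R)=0$. Therefore
\[
\mathrm{YB}(R')\equiv z^mc(w)+w^mc'(z)+z^mw^mc'',
\]
where $c$ and $c'$ have degree less than $m$, and $c,c',c''$ have weight zero in each tensor factor. The equation $\mathrm{YB}(e^{-\bt}R)=0$ now becomes
\begin{equation}\label{step}
z^m\Xi(w)+w^m\Xi'(z)+z^mw^m\big([\rho_{12},\rho_{23}]+\rho^+_{13}-\rho^-_{13}+c''\big)\equiv0,
\end{equation}
where
\[
\Xi=[\rho_{12},\Theta_{23}R'_{23}]+\Theta_{23}c\qquad\text{and}\qquad\Xi'=[\Theta_{12}R'_{12},\rho_{23}]+\Theta_{12}c'.
\]

\smallskip\emph{Step 2: relations with the earlier generators.}
By \eqref{step}, the series
\begin{equation}\label{Xi}
\Theta_{23}^{-1}\Xi=\Theta_{23}^{-1}[\rho_{12},\Theta_{23}]R'_{23}+\big([\rho_{12},R'_{23}]+c\big)
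\end{equation}
vanishes modulo $w^m$. Suppose some $y_k$ fails to commute with some $e_i$, and choose such a pair with $p=m_i$ minimal. By \eqref{Theta}, the first summand of \eqref{Xi} has the nonzero leading term
\[
w^p\sum_k\sum_{i:\,m_i=p}x_k\otimes[y_k,e_i]\otimes f_i.
\]
This term has only nonzero weights in the third factor, whereas the second summand of \eqref{Xi} has weight zero there. As $p<m$, this is a contradiction.

So every $y_k$ commutes with every $e_i$, and the first summand of \eqref{Xi} is zero. The second summand has degree less than $m$, so it is zero too. Thus $\Xi=0$. Taking components of nonzero weight in the first factor, we also see that $y_k$ commutes with the first legs of $R'$ whenever $\beta_k\neq0$.

The same argument applies to $\Xi'$, with the first and third factors exchanged. It shows that $\Xi'=0$, that every $x_k$ commutes with every $f_i$, and that $x_k$ commutes with the second legs of $R'$ whenever $\beta_k\neq0$.

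\smallskip\emph{Step 3: the new generators.}
What remains of \eqref{step} is $[\rho_{12},\rho_{23}]+\rho_{13}^+-\rho^-_{13}=-c''$. Comparing the coefficients of $x_k\otimes(\,\cdot\,)\otimes y_l$ gives
\[
[x_l,y_k]=\delta_{kl}\,(K_{\beta_k}-K_{\beta_k}^{-1})\qquad\text{unless }\beta_k=\beta_l=0.
\]
Together with Step 2, this shows that the pairs $(x_k,y_k)$ with $\beta_k\neq0$ may be adjoined to the Chevalley system, with degree $m$. Replace $R'$ by
\[
R'+z^m\sum_{k:\,\beta_k=0}x_k\otimes y_k.
\]
The legs of this polynomial are spanned by matrices of weight zero, each of which commutes with at least one member of every pair $(e_i,f_i)$ of the enlarged system. By Lemma \ref{L:chev}\,(1), they commute with both. By \eqref{Theta}, we now have $e^{-\bt}R\equiv\Theta R'$ modulo $z^{m+1}$. This completes the inductive step.

The system stops growing after finitely many steps, and in the limit $e^{-\bt}R=\Theta R'$. Since $R$ and $e^{\bt}\Theta$ are solutions, so is $R'$.
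\end{proof}

\section{Solvable solutions}\label{S:solvable}

This section proves an analogue of Lie's theorem for the solvable solutions of Definition \ref{D:solv}, in the additive and multiplicative cases together.

\begin{theorem}\label{T:Lie}
Let $R$ be a solvable solution. There is a flag in $V$, stable under $\A(R)$ and under the commutant of $\A(R)$, such that $R$ acts by a scalar series on the tensor product of any two successive quotients.
\end{theorem}

We call a solution \emph{block scalar} if there is a decomposition $V=\bigoplus_aV_a$ such that it acts by a scalar series on each $V_a\otimes V_b$. The theorem will follow from three propositions.

\subsection{Closed orbits}

\begin{proposition}\label{P:closed}
A solvable solution $R$ with closed $\GL(V)$-orbit is block scalar.
\end{proposition}
\begin{proof}
Let $\mathsf Z$ be the algebra of semisimple central elements of $\A(R)$. We show by induction on $j$ that $\rho=R^{(j)}$ lies in $\mathsf Z\otimes\mathsf Z$, which is enough.

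By the inductive hypothesis, $F=\sum_{i<j}R^{(i)}s^i$ has its legs in $\mathsf Z$. So $F^{-1}R=1+\rho s^j+\cdots$ is a solution. Apply Lemma \ref{L:first} to it. Since the legs of $\rho$ commute with $\mathsf Z$, we get
\begin{equation}\label{legsym}
[\square_jx,R]=0\quad\text{for every second leg $x$ of $\rho$.}
\end{equation}
The same holds for $R_{21}$ and the first legs of $\rho$.

\smallskip\emph{The additive case.}
By Theorem \ref{T:GIT}\,(2), the Lie algebra $\s=\s(R)$ is reductive, and its centre $\mathfrak z$ consists of semisimple matrices. By \eqref{legsym}, $\rho$ is an invariant element of $\s\otimes\s$. Hence $[\rho_{12},\rho_{13}]=-[\rho_{12},\rho_{23}]=[\rho_{13},\rho_{23}]$. The part of degree $-2j$ in equation \eqref{add} for $F^{-1}R$ therefore reads
\[
\big(u^j+v^j-(u+v)^j\big)\,[\rho_{12},\rho_{13}]=0.
\]
So $[\rho_{12},\rho_{13}]$ is zero if $j>1$. If $j=1$, it is nilpotent by hypothesis. In both cases Lemma \ref{L:classical} gives $\rho\in\mathfrak z\otimes\mathfrak z$.

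It remains to see that each $\zeta\in\mathfrak z$ commutes with $\A(R)$. Let $\mathsf P$ be the centralizer of $\zeta$ in $\E$, and assume that it contains the second legs of the coefficients preceding $R^{(i)}$. Let $x$ be a second leg of $R^{(i)}$. In \eqref{first}, the terms $R$, $D$ and $D'$ commute with $\square\zeta$. Hence each component of $x$ of nonzero $\operatorname{ad}\zeta$-eigenvalue lies in $\s$. Such a component is zero, because $\zeta$ is central in $\s$. So $x\in\mathsf P$. By induction $\mathsf P$ contains all second legs, and by symmetry all first legs.

\smallskip\emph{The multiplicative case.}
Let $T$ be a maximal torus of the stabilizer of $R$. Write $\rho=\sum_kx'_k\otimes x_k$, where $\{x'_k\}$ and $\{x_k\}$ are linearly independent families of $T$-weight vectors of opposite weights. The coefficient of $z^jw^j$ in equation \eqref{mult} for $F^{-1}R$ gives $[\rho_{12},\rho_{23}]=0$. In particular, $[x_k,x'_k]=0$.

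Let $x_k=x_{\mathrm s}+x_{\mathrm n}$ be the Jordan decomposition. Then $\square_jx_{\mathrm s}+\square_jx_{\mathrm n}$ is the Jordan decomposition of $\square_jx_k$ over $\C(\!(z)\!)$, so both summands commute with $R$. The eigenvalues of $\operatorname{ad}\square_jx_{\mathrm s}$ have the form $\lambda+z^j\nu$, where $\lambda$ and $\nu$ are eigenvalues of $\operatorname{ad}x_{\mathrm s}$. They vanish only when $\lambda=\nu=0$. Hence $x_{\mathrm s}$ commutes with all legs of $R$, and so $x_{\mathrm s}\in\mathsf Z$.

Suppose that $x_{\mathrm n}\neq0$. It has the same $T$-weight as $x_k$, so Lemma \ref{L:triple} provides a triple $(x_{\mathrm n},h,y)$ for which $R$ has nonnegative $h$-weights. The weight zero component of $R$ lies in the closure of the orbit of $R$, hence in that orbit. It is fixed both by $T$ and by the one-parameter subgroup generated by $h$, which commutes with $T$. Since the maximal tori of its stabilizer have dimension $\dim T$, we conclude that $h\in\operatorname{Lie}T$.

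It follows that $x_k$ has $h$-weight $2$, so $x'_k$ has $h$-weight $-2$. But $x'_k$ commutes with $x_k$, hence with $x_{\mathrm n}$, and a highest weight vector cannot have negative weight. So $x_{\mathrm n}=0$ and $x_k\in\mathsf Z$. By symmetry, $x'_k\in\mathsf Z$.
\end{proof}

\subsection{Separation of blocks}

\begin{proposition}\label{P:blocks}
Let $R$ be a normalized solution whose weights for a grading $\gamma$ are nonnegative. Suppose that its weight zero component $R^0$ is block scalar. After conjugating $R$ by an element of $\GL(V)$ which leaves these properties and $R^0$ unchanged, the legs of $R^0$ are central elements of $\A(R)$.
\end{proposition}
\begin{proof}
Let $R^0$ act on $V_a\otimes V_b$ by $g_{ab}$. By merging blocks, we may assume the following.
\begin{equation}\label{distinct}
\text{If }a\neq a',\text{ then }g_{ac}\neq g_{a'c}\text{ or }g_{ca}\neq g_{ca'}\text{ for some }c.
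\end{equation}
Then $\A(R^0)$ is spanned by the projectors onto the $V_a$. They commute with $\gamma$, because $\operatorname{ad}\gamma$ restricts to a derivation of this commutative semisimple algebra.

Let $\E'=\bigoplus_a\End V_a$. Suppose that $R$ has block components outside $\E'\otimes\E'$, and let $\rho$ be the part of these of lowest weight $\mu>0$. In the Yang--Baxter equation, take the components of weight $\mu$ outside $(\E')^{\otimes3}$. Each term that contributes has one factor $\rho$ and two factors $R^0$.

Consider first a component of $\rho$ mapping $V_a\otimes V_b$ to $V_{a'}\otimes V_{b'}$, with $a\neq a'$ and $b\neq b'$. If it is nonzero, then placing it in factors $12$ and in factors $23$ yields
\[
g_{ac}(s_{13})g_{bc}(s_{23})=g_{a'c}(s_{13})g_{b'c}(s_{23}),\qquad g_{ca}(s_{12})g_{cb}(s_{13})=g_{ca'}(s_{12})g_{cb'}(s_{13})
\]
for all $c$. All these series have constant term $1$, so this contradicts \eqref{distinct}.

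Now fix $a\neq a'$. Let $X_b$ and $X'_b$ be the components of $\rho$ in $\Hom(V_a,V_{a'})\otimes\End V_b$ and $\End V_b\otimes\Hom(V_a,V_{a'})$. Put $p_b=g_{a'b}-g_{ab}$ and $p'_b=g_{ba'}-g_{ba}$. The components of the equation which change the block only in the first, the second, or the third factor read
\begin{align*}
X_b(s_{12})_{12}\;p_c(s_{13})&=X_c(s_{13})_{13}\;p_b(s_{12}),\\
X'_b(s_{12})_{12}\;p_c(s_{23})&=X_c(s_{23})_{23}\;p'_b(s_{12}),\\
X'_b(s_{13})_{13}\;p'_c(s_{23})&=X'_c(s_{23})_{23}\;p'_b(s_{13}).
\end{align*}
Suppose some $p_c$ is nonzero. Separating variables in the first equation gives a constant $y_{a'a}\in\Hom(V_a,V_{a'})$ with $X_b=p_b\,(y_{a'a}\otimes1)$ for all $b$. The second equation then gives $X'_b=p'_b\,(1\otimes y_{a'a})$. If all $p_c$ vanish, then some $p'_c$ is nonzero by \eqref{distinct}, and the third and second equations give the same conclusion.

Thus $\rho=[R^0,\square y]$, where $y=\sum y_{a'a}$ has weight $\mu$. Conjugation by $1+y$ removes $\rho$ and otherwise changes $R$ only in weights greater than $\mu$. There are finitely many weights, so after finitely many such steps all the legs of $R$ lie in $\E'$. They then commute with $\A(R^0)$.

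Finally, let $\phi$ be the normalized trace on $V_b$. The leg $(1\otimes\phi)R^{(j)}$ is the sum of $(1\otimes\phi)(R^0)^{(j)}\in\A(R^0)$ and a nilpotent element of $\E'$. The first summand is its semisimple part, and so lies in $\A(R)$. The same holds for second legs. These elements generate $\A(R^0)$.
\end{proof}

\subsection{Unstable solutions}
The next proposition is the key point of the argument.

\begin{proposition}\label{P:null}
Let $R\neq1$ be a normalized solution such that all the weights of $R-1$ are positive for some grading. There is a flag in $V$, stable under $\A(R)$ and its commutant, for which the induced solution on $\gr V$ is $1$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{T:GIT}\,(3) to $X=R-1$, and let $\gamma$ be a maximizing grading. Let $\rho$ be the component of $R-1$ of lowest weight $\mu=\mu(\gamma)>0$. The commutant of $\A(R)$ is spanned by invertible matrices, which fix $R$. It therefore preserves the flag of $\gamma$.

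Let $\mathsf P$ be the algebra of matrices with nonnegative weights, that is, of matrices which preserve the flag. It suffices to show that $\A(R)\subset\mathsf P$, since $R-1$ then induces zero on $\gr V\otimes\gr V$. By symmetry we need only consider second legs.

Suppose that some second leg of $R^{(j)}$ is not in $\mathsf P$, with $j$ minimal. Let $x\neq0$ be the component of this leg of lowest weight $-m<0$. Write \eqref{first} for this leg, substitute $R=1+(R-1)$, and take the component of weight $\mu-m$. Since $D$ and $D'$ have nonnegative weights, the result is
\begin{equation}\label{key}
[\rho,\square_jx]=\delta,
\end{equation}
where $\delta$ is the component of $D'-D$ of weight $\mu-m$.

In the additive case, the left side of \eqref{key} involves only negative powers of $u$, while $\delta$ is a polynomial. Hence $\rho$ commutes with $\square_jx$.

In the multiplicative case, the operation $Z(z)\mapsto z^jZ_{21}(z^{-1})$ fixes $\square_jx$. By Lemma \ref{L:first}, it sends $\delta$ to $-\delta$. Applying it to \eqref{key} and adding the two equations, we find that $\rho(z)+\rho_{21}(z^{-1})$ commutes with $\square_jx$. The two summands of this series involve disjoint sets of powers of $z$.

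In both cases, Lemma \ref{L:triple} gives a triple $(x,h,y)$ such that $[\gamma,h]=0$ and $\rho$ has nonnegative $h$-weights. The other components of $R-1$ have $\gamma$-weight greater than $\mu$. Therefore
\[
\mu(\gamma+\epsilon h)\ge\mu(\gamma)\quad\text{for all small rational }\epsilon>0.
\]
On the other hand,
\[
\tr(\gamma h)=\tr([\gamma,x]y)=-m\tr(xy)=-\tfrac m2\tr(h^2)<0.
\]
So $\tr(\gamma+\epsilon h)^2<\tr\gamma^2$ for small $\epsilon>0$. This contradicts the choice of $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Lie}}
By Theorem \ref{T:GIT}\,(1), there is a grading for which $R$ has nonnegative weights and its weight zero component $R^0$ has a closed orbit. Being a limit of conjugates of $R$, the series $R^0$ is a solvable solution. It is block scalar by Proposition \ref{P:closed}. By Proposition \ref{P:blocks}, we may assume that its block projectors are central elements of $\A(R)$.

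Then $\widetilde R=(R^0)^{-1}R$ is a solution with legs in $\A(R)$, and $\widetilde R-1$ has positive weights. Take the flag given by Proposition \ref{P:null} for $\widetilde R$, or the trivial flag if $\widetilde R=1$. The commutant of $\A(\widetilde R)$ contains both $\A(R^0)$ and the commutant of $\A(R)$. So the flag is stable under $\A(R)$ and its commutant. Refine it, using the block projectors, until each successive quotient belongs to a single block. On the tensor product of two quotients, $\widetilde R$ acts as $1$ and $R^0$ acts as a scalar. \qed

\section{The classification}\label{S:final}

\subsection{Proof of Theorem \ref{T:flag}}
By Theorems \ref{T:Yfactor} and \ref{T:Ufactor}, we have $R=\cR\cdot R'$ with $R'$ solvable. Here $\cR$ is a product of Yangian $R$-matrices, respectively $e^{\bt}\Theta$. Let $\mathsf B$ be the image of $\bigotimes_kY(\g_k)$, respectively the algebra generated by $\ft$ and the $e_i,f_i$. It contains the legs of $\cR$ and commutes with $\A(R')$.

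The flag given by Theorem \ref{T:Lie} for $R'$ is stable under the algebra $\mathsf B\cdot\A(R')$. Refine it to a composition series for this algebra. Its members are invariant subspaces for $R$, and $R'$ acts by a scalar on the tensor product of any two composition factors. If $W$ is a composition factor, then $\operatorname{rad}(\mathsf B)W$ is a proper submodule and so is zero. Hence $W$ is a direct sum of irreducible $\mathsf B$-modules $W_a$. This proves the theorem in the additive case.

In the multiplicative case, use \eqref{t0}. The legs of the $\bt_k$ are polynomials in the $K_i$. The legs of $\bt_0$ are central in $\mathsf B$, so they act by scalars on each $W_a$. Thus $W_a$ is irreducible over $\bigotimes_kU_{q_k}(\mathfrak a_k)$, and $e^{\bt_0}$ contributes only a constant on $W_a\otimes W_b$. \qed

\subsection{Proof of Theorem \ref{T:irr}}
In the multiplicative case, first make $R(0)$ symmetric by a twist. This preserves irreducibility, by Lemma \ref{L:twist}. The flag of Theorem \ref{T:flag} is then trivial, and there is a single summand $W_a=V$. An irreducible finite-dimensional module over a tensor product of algebras is a tensor product of irreducible modules. This gives the formulas in (1) and (2).

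Conversely, let $R$ be a product as in (1). It is a solution, and its first coefficient is $\sum_k\hbar_k\Omega^k$ plus a scalar. The second legs of this coefficient span an ideal of $\s(R)$ with derived algebra $\bigoplus_k\g_k$. So the $\g_k$ are ideals of $\s(R)$, and the pairs $(\g_k,\hbar_k)$ are determined by $R$. The given action of $Y(\g_k)$ satisfies \eqref{inter} for $R(\hbar_ku)$. By Proposition \ref{P:Y}\,(1), it is determined by $R$ up to a shift, and its image lies in $\A(R)$. This proves both uniqueness and irreducibility.

Finally, let $R$ be a product as in (2). It is a solution, and $\A(R)$ contains the legs of $e^{\pm\bt}$. It therefore contains the $K_i$ and the legs of $\Theta$. By \eqref{Theta} and induction on $m_i$, it contains all the $e_i$ and $f_i$. So $R$ is irreducible. \qed

\subsection{Consequences}

\begin{corollary}\label{C:auto}
Let $R\in1+u^{-1}\End(V^{\otimes2})\fs{u^{-1}}$ be an irreducible solution of \eqref{add}.
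\begin{enumerate}
\item $R(u)$ is a scalar series times a rational function, and $R(u)R_{21}(-u)$ is a scalar.
\item The symmetry algebra of $R$ is $\C\oplus\g_1\oplus\dots\oplus\g_n$. In particular, it is nonabelian if $\dim V>1$.
\item $R$ is determined up to a scalar by its coefficients $R^{(1)}$ and $R^{(2)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
On $V_k\otimes V_k$, equation \eqref{inter} is a linear system defined over $\C(u)$. By Lemma \ref{L:dense}, its solution space is one-dimensional. Together with the unitarity of $\cR(u)$, this gives (1).

Formula \eqref{J} recovers the Yangian actions, up to shifts, from $R^{(1)}$ and $R^{(2)}$. A shift of $V_k$ does not change the solutions of \eqref{inter} on $V_k\otimes V_k$, which gives (3). The same formula shows that a symmetry which commutes with all the $\g_k$ commutes with all the $Y(\g_k)$. Schur's lemma then gives (2).
\end{proof}

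\begin{remark}
Theorem \ref{T:irr} reduces the list of solutions in a given dimension to a list of Yangian modules. Up to a scalar and a rescaling of $u$, the irreducible admissible additive solutions in dimensions $2$, $3$ and $4$ are as follows.
\begin{itemize}
\item In dimension $2$, there is only Yang's solution $1+P/u$.
\item In dimension $3$, there are Yang's solution and the spin $1$ solution for $\fsl_2$.
\item In dimension $4$, there are Yang's solution, the solution for the vector representation of $\mathfrak{sp}_4$, the spin $3/2$ solution, and two one-parameter families. The first family comes from the irreducible $Y(\fsl_2)$-modules $\C^2\otimes\tau_c^*\C^2$. The second consists of the products $(1+P/u)\otimes(1+\hbar P/u)$ with $\hbar\neq0$.
\end{itemize}
\end{remark}

\end{document}
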